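\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{pg}[subsection]{}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\mls}{\mathscr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[The Picard group of the moduli of K3 surfaces]{The Picard group of the moduli stack of K3 surfaces in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

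\begin{abstract}
We prove the Noether--Lefschetz conjecture for the moduli stack of K3 surfaces of degree $2d$ in every positive characteristic, including the characteristics dividing $2d$.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $d\geq 1$. Let $\mls K_{2d}$ be the stack over $\Z$ of K3 surfaces with a primitive nef class of self-intersection $2d$, and let $\mls M_{2d}$ be the open substack where this class is ample. For an algebraically closed field $k$, a prime divisor on $\mls K_{2d,k}$ or $\mls M_{2d,k}$ is a \emph{Noether--Lefschetz divisor} if the surface at its geometric generic point has Picard number at least $2$. Maulik and Pandharipande \cite{MaP} conjectured that these divisors span $\Pic(\mls K_{2d,\C})\otimes\Q$, and Bergeron, Li, Millson and Moeglin \cite{BLMM} proved this using automorphic forms. We show here that the conjecture also holds in characteristic $p$, with no condition on $p$ or $d$.

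Recall how line bundles are specialized. If $T$ is smooth over a discrete valuation ring, a line bundle on the generic fiber extends to $T$. Two extensions differ by a divisor supported on the closed fiber. The components of that fiber are disjoint, so the two extensions have isomorphic restrictions to it. Now let $k$ be algebraically closed of characteristic $p>0$, and fix embeddings of $\Fb$ in $k$ and of $\Qb$ in an algebraic closure of $W(\Fb)[1/p]$. For a smooth scheme or Deligne--Mumford stack $T$ of finite type over $\Z_{(p)}$, working over finite extensions of $W(\Fb)$ gives a homomorphism
\[
\spe:\Pic(T_{\Qb})\rightarrow\Pic(T_k).
\]
This also makes sense for $\mls M_{2d}$, because $\mls M_{2d,k}$ and its smooth locus have the same Picard group (see \ref{K3local}).

\begin{thm}\label{thm1}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $d\geq 1$.
\begin{enumerate}
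\item[(i)] The map $\spe:\Pic(\mls M_{2d,\Qb})\otimes\Q\rightarrow\Pic(\mls M_{2d,k})\otimes\Q$ is surjective.
\item[(ii)] The vector spaces $\Pic(\mls M_{2d,k})\otimes\Q$ and $\Pic(\mls K_{2d,k})\otimes\Q$ are spanned by Noether--Lefschetz divisors.
\end{enumerate}
\end{thm}

\begin{rem}
By (i), the rank of $\Pic(\mls M_{2d,k})$ is at most the rank over $\C$. We do not assert that the two are equal.
\end{rem}

We deduce \ref{thm1} from a result on Shimura varieties. Let $(L,Q)$ be a quadratic lattice of signature $(n+1,2)$ which is self-dual at $p$. Let $S$ be the smooth integral model over $\Z_{(p)}$ of the Shimura variety of $\mathrm{GSpin}(L)$, with hyperspecial level at $p$ and sufficiently small level away from $p$ \cite{Kisin,KM}. It carries the Kuga--Satake abelian scheme $A$. For $m\geq1$ the special divisor $Z(m)\rightarrow S$ classifies special endomorphisms $x$ of $A$ with $x\circ x=m$. By a \emph{special divisor of degree $m$ with level structure} we mean a finite \'etale $Z(m)$-scheme $Z$ whose complex components are quotients of the symmetric domain of $\mathrm{SO}(n,2)$ by congruence subgroups. The scheme $Z(m)$ is itself an example.

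\begin{thm}\label{thm2}
Assume $n\geq 6$. Let $Z$ be a special divisor of degree $m$ with level structure, and let $P\subset Z$ be the open subscheme where $Z$ is smooth over $\Z_{(p)}$. Then the cokernel of
\[
\spe:\Pic(Z_{\Qb})=\Pic(P_{\Qb})\rightarrow\Pic(P_k)
\]
is a $p$-primary torsion group. If $p^2\nmid m$, the kernel is also $p$-primary torsion.
\end{thm}

\begin{rem}
For $p\nmid 2d$, Theorem \ref{thm1} is what one expects from \cite{BLMM} and the compactifications of \cite{MP19}; compare Moriwaki's theorem \cite{Mor} for the moduli of curves. The main point is the case $p^2\mid d$, which corresponds to $p^2\mid m$. Then $P_k$ is not dense in $Z_k$. The remaining components of $Z_k$ are nonreduced and meet the closure of $P_k$ along divisors. The same case was excluded from Madapusi Pera's theorem that $\mls M_{2d,k}$ is irreducible \cite{MP15}, and irreducibility was later treated in general in \cite{Mad}.

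We cut $Z$ down to a projective scheme on which, up to a power of $p$, there is no obstruction to deforming line bundles. To use this, a line bundle on $P_k$ must first be extended over the other components. We show that they are attached to the closure of $P_k$ exactly along their Hasse divisors. These are ample, so Grothendieck's Lefschetz theorem provides the extension.
\end{rem}

\begin{rem}
Every line bundle under consideration descends to a countable algebraically closed subfield of $k$. We therefore assume from now on that $k$ is countable.
\end{rem}

\section{Special divisors}

\begin{pg}\label{facts}
Let $\mls H=H^1_{\mathrm{dR}}(A/S)$, with Hodge subbundle $\Fil\subset\mls H$ and Gauss--Manin connection $\nabla$. We use the following facts. For (a)--(d) see \cite[\S\S4--5]{MP16}, and see \cite[\S4]{AGHM} and \cite[\S6]{HM} for treatments including $p=2$. For (e) see \cite[\S5.2]{MP19}.
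\begin{enumerate}
\item[(a)] The special endomorphisms form a saturated subgroup of the group of all endomorphisms, and an infinitesimal deformation of a special endomorphism is special. The morphism $Z(m)\rightarrow S$ is finite and unramified, and \'etale locally it is the inclusion of an effective Cartier divisor. The scheme $Z(m)$ is flat over $\Z_{(p)}$ of relative dimension $n$, with smooth generic fiber.
\item[(b)] There is a subbundle $\mls V\subset\mls End(\mls H)$, stable under $\nabla$, on which $v\circ v=Q(v)$ defines a quadratic form. The bilinear form $[v,w]=vw+wv$ is perfect. There is an isotropic line subbundle $\omega\subset\mls V$ such that a local generator $e$ of $\omega$ has kernel and image equal to $\Fil$.
\item[(c)] The Kodaira--Spencer map $t\mapsto(e\mapsto\nabla_te)$ is an isomorphism from the relative tangent bundle of $S$ to $\mls Hom(\omega,\omega^\perp/\omega)$.
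\item[(d)] In characteristic $p$ the bundle $\mls V$ comes from a subcrystal $\mls V_{\mathrm{cris}}$ of $\mls End(\mls H_{\mathrm{cris}})$, which is locally a direct summand and contains the realizations of special endomorphisms. At a $k$-point, conjugation by Frobenius preserves $\mls V_{\mathrm{cris}}[1/p]$.
\item[(e)] The bundle $\omega$ is ample. The scheme $S$ is open in a projective $\Z_{(p)}$-scheme $S^*$, its minimal compactification, and the fibers of $S^*-S$ have dimension at most $1$.
\end{enumerate}
\end{pg}

Below, $e$ always denotes a local generator of $\omega$, and $e'$ a local section of $\mls V$ with $[e,e']=1$.

\begin{lem}\label{linalg}
A section $v$ of $\mls V$ preserves $\Fil$ if and only if $[e,v]=0$. If $v$ annihilates $\Fil$ then $v\in\omega$. Moreover $\mls H=\Fil\oplus\, e'\Fil$. These statements hold after any base change.
\end{lem}
\begin{proof}
For $a\in\Fil=\mathrm{Ker}(e)$ we have $e(va)=[e,v]a$. This gives the first and third statements. If $v$ annihilates $\Fil$, then $v\in\omega^\perp$, so $v=ce+w$ with $w$ orthogonal to $e$ and $e'$. The endomorphism $w$ annihilates $\Fil$ and anticommutes with $e'$. It therefore annihilates $e'\Fil$ as well, and $w=0$.
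\end{proof}

\begin{pg}\label{GMcrit}
Let $T$ be an $S_k$-scheme and $T_0\subset T$ a closed subscheme defined by an ideal of square zero. Give this ideal the divided powers with $\gamma_i=0$ for $i\geq2$. They are nilpotent, also for $p=2$. A special endomorphism $x$ over $T_0$ has a crystalline realization $x_T\in\mls V(T)$. By Grothendieck--Messing theory \cite{Mes}, $x$ extends to $T$ if and only if $x_T$ preserves $\Fil$. By \ref{linalg} this condition reads
\begin{equation}\label{obstruction}
[e,x_T]=0.
\end{equation}

If $p^2\mid m$, the morphism $Z(m/p^2)\rightarrow Z(m)$ sending $y$ to $py$ is a finite monomorphism, hence a closed immersion. Let $I\subset Z_k$ be the inverse image of $Z(m/p^2)_k$. If $p^2\nmid m$, let $I$ be empty. Both $I$ and $Z_k$ are local complete intersections of pure dimension $n$.
\end{pg}

\begin{lem}\label{primitive}
At a $k$-point of $Z_k-I$ the de Rham realization $x_{\mathrm{dR}}\in\omega^\perp$ is nonzero, and $Z_k$ is smooth there if and only if $x_{\mathrm{dR}}\notin\omega$. The scheme $Z_k-I$ has only finitely many singular points.
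\end{lem}
\begin{proof}
The fiber of $\mls H$ is the Dieudonn\'e module of $A[p]$. If $x_{\mathrm{dR}}=0$ then $x$ annihilates $A[p]$, so $x$ is divisible by $p$ and the point lies in $I$. Applying \eqref{obstruction} over $k[\epsilon]/(\epsilon^2)$, we find that the tangent space of $Z_k$ is
\begin{equation}\label{tangent}
\{t\ :\ [\nabla_te,x_{\mathrm{dR}}]=0\}.
\end{equation}
By \ref{facts}(c) this is a hyperplane unless $x_{\mathrm{dR}}\in\omega$. If the singular locus of $Z_k-I$ contained a smooth curve, then along this curve $\omega$ would be generated by the horizontal section $x_{\mathrm{dR}}$. The curve is unramified over $S_k$, so this contradicts \ref{facts}(c).
\end{proof}

\begin{pg}\label{slice}
By Zariski's main theorem, $Z$ is dense and open in a finite $S^*$-scheme $Z^*$. Since $Z\rightarrow S$ is finite, $Z^*-Z$ lies over $S^*-S$, and its fibers have dimension at most $1$. Fix an embedding $Z^*\subset\mathbb P^r_{\Z_{(p)}}$.

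Let $k'$ be an algebraic closure of the field obtained from $k$ by adjoining the coefficients of two generic linear forms. Lift these forms to $W=W(k')$, and let $\Lambda\subset\mathbb P^r_W$ be their zero scheme. For a subscheme $T\subset\mathbb P^r_k$ we write
\[
T_\Lambda=T_{k'}\cap\Lambda.
\]
If $\dim T\leq1$ then $T_\Lambda$ is empty. If $T$ is integral of dimension at least $3$, then by Bertini's theorems \cite[6.3]{Jou} the scheme $T_\Lambda$ is integral of dimension $\dim T-2$, and it is smooth if $T$ is smooth.

Set $X=Z^*_W\cap\Lambda$. Its closed fiber $X_0$ misses $Z^*-Z$, so $X$ is a projective $W$-scheme contained in $Z_W$. The two linear forms are a regular sequence on the Cohen--Macaulay scheme $Z_{k'}$, so $X$ is flat over $W$.

Identify an algebraic closure of $K=W[1/p]$ with $\C$, which is possible because $k'$ is countable. We regard $\Qb$ as a subfield compatibly with the embeddings fixed in the introduction. The coefficients of the lifted forms are algebraically independent over $\Q$, so $X_\C$ is a generic linear section of $Z_\C$. In particular it is smooth, and $X\cap P_W$ is smooth over $W$.
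\end{pg}

\begin{lem}\label{char0}
We have $H^2(X_K,\mls O)=0$, and the maps
\[
\Pic(Z_{\Qb})\rightarrow\Pic(X_\C)\rightarrow H^2(X_\C,\Z)
\]
are isomorphisms.
\end{lem}
\begin{proof}
Since $n\geq 6$, we have $H^1(Z_\C,\Q)=0$, and $H^2(Z_\C,\Q)$ is spanned by classes of special divisors \cite{BLMM}. These divisors are defined over $\Qb$.

We first check that $c_1:\Pic(Z_{\Qb})\rightarrow H^2(Z_\C,\Z)$ is bijective. A smooth compactification of $Z_{\Qb}$ has irregularity zero, so $\Pic(Z_{\Qb})$ is finitely generated. By the Kummer sequence, a line bundle whose Chern class is divisible by $a$ is an $a$-th power. Hence $c_1$ is injective. Given $\alpha\in H^2(Z_\C,\Z)$, some multiple $a\alpha$ with $a>0$ is a Chern class, and so $a\alpha=a\,c_1(\mls N)$ for some $\mls N$. The $a$-torsion class $\alpha-c_1(\mls N)$ comes from $H^1(Z_{\Qb},\mu_a)$, and is therefore a Chern class too.

By the Lefschetz theorem for generic linear sections of smooth quasi-projective varieties \cite[II.1.2]{GM}, the restriction $H^i(Z_\C,\Z)\rightarrow H^i(X_\C,\Z)$ is bijective for $i<n-2$. Thus $H^1(X_\C,\Q)=0$, and $H^2(X_\C,\Q)$ is spanned by divisor classes. Hodge theory gives $H^1(X_\C,\mls O)=H^2(X_\C,\mls O)=0$, and the lemma follows.
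\end{proof}

\section{When $p^2$ does not divide $m$}\label{section3}

We begin with this case because it requires no further study of the singularities of $Z$. Statements \ref{nil}--\ref{weil} hold for all $m$, and will be used again in section \ref{section5}.

\begin{lem}\label{nil}
Let $T$ be a noetherian scheme on which $p$ is nilpotent, and let $T_0\subset T$ be defined by a nilpotent ideal $J$. Then the kernel and cokernel of $\Pic(T)\rightarrow\Pic(T_0)$ are annihilated by a power of $p$.
\end{lem}
\begin{proof}
The surjection $\mls O_T^*\rightarrow\mls O_{T_0}^*$ has kernel $1+J$, which is annihilated by a power of $p$.
\end{proof}

The next argument is standard; compare \cite[\S3]{BO}.

\begin{lem}\label{lift}
The cokernel of $\Pic(X)\rightarrow\Pic(X_0)$ is annihilated by a power of $p$.
\end{lem}
\begin{proof}
Let $\widehat X$ be the $p$-adic completion of $X$, and let $X_1=X\otimes W/p^2$. Since $X$ is flat over $W$, the map $a\mapsto\exp(p^2a)$ gives an exact sequence
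\[
0\rightarrow\mls O_{\widehat X}\rightarrow\mls O_{\widehat X}^*\rightarrow\mls O_{X_1}^*\rightarrow1.
\]
Using Grothendieck's comparison and existence theorems we obtain an exact sequence
\[
\Pic(X)\rightarrow\Pic(X_1)\rightarrow H^2(X,\mls O_X).
\]
The last term is a finitely generated torsion $W$-module by \ref{char0}. Now apply \ref{nil} to $X_0\subset X_1$.
\end{proof}

\begin{prop}\label{compare}
For every $\mls L\in\Pic(X_0)$ there are a power $q$ of $p$ and a line bundle $\mls N\in\Pic(Z_{\Qb})$ such that $\mls L^q$ and $\spe(\mls N)$ have isomorphic pullbacks to $(P_k)_\Lambda$.
\end{prop}
\begin{proof}
By \ref{lift} some $\mls L^q$ extends to a line bundle $\widetilde{\mls L}$ on $X$. By \ref{char0} there is an $\mls N\in\Pic(Z_{\Qb})$ whose pullback to $X_\C$ is isomorphic to $\widetilde{\mls L}_\C$. Both $\mls N$ and this isomorphism are defined over a finite extension of $K$. Let $O$ be its ring of integers, and extend $\mls N$ to $P_O$. On the smooth $O$-scheme $X_O\cap P_O$, this extension and $\widetilde{\mls L}$ agree on the generic fiber. As recalled in the introduction, they then agree on the closed fiber $(P_k)_\Lambda$.
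\end{proof}

To return from the linear section to the whole variety we use a form of Weil's equivalence criterion \cite{Weil}.

\begin{lem}\label{weil}
Let $U\subset\mathbb P^r_k$ be a smooth connected locally closed subvariety of dimension at least $6$, whose complement in its closure has dimension at most $1$. Then $\Pic(U)\rightarrow\Pic(U_\Lambda)$ is injective.
\end{lem}
\begin{proof}
Let $G$ be the Grassmannian of linear subspaces of codimension $2$. For a dense open $G_0\subset G$ put
\[
\mls U=\{(u,\lambda)\in U\times G_0\ :\ u\in\lambda\}.
\]
This is open in a Grassmann bundle over $U$, so $\mls U\rightarrow U$ is smooth and $\mls U\times_U\mls U$ is integral. The generic fibers of $\mls U\rightarrow G$ and of $\mls U\times_U\mls U\rightarrow G^2$ are proper and geometrically integral. The generic fiber of the triple product over $G^3$ is nonempty.

Suppose $\mls E\in\Pic(U)$ is trivial on $U_\Lambda$. Then it is trivial on the generic fiber of $\mls U\rightarrow G$, since the Picard group of a proper geometrically integral scheme injects under field extension. After shrinking $G_0$ we obtain a trivialization $s$ of the pullback of $\mls E$ to $\mls U$. On $\mls U\times_U\mls U$ we have
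\[
s(u,\lambda)=c(\lambda,\lambda')\,s(u,\lambda')
\]
for some $c\in k(G^2)^*$. The triple product shows that $c(\lambda,\lambda')c(\lambda',\lambda'')=c(\lambda,\lambda'')$. Taking for $\lambda''$ a general $k$-point, we get $c(\lambda,\lambda')=b(\lambda)/b(\lambda')$ with $b\in k(G)^*$.

Shrink $G_0$ so that $b$ is a unit. Then $s/b$ descends to a trivialization of $\mls E$ on the open image of $\mls U$ in $U$. The complement of this image misses a general $\lambda$, so it has dimension at most $1$. Hence $\mls E$ is trivial.
\end{proof}

\begin{pg}
We now prove \ref{thm2} when $p^2\nmid m$. By \ref{primitive} the set $Z_k-P_k$ is finite. Therefore $X_0=(P_k)_\Lambda$, and \ref{weil} applies to each connected component of $P_k$. Given $\mls L\in\Pic(P_k)$, apply \ref{compare} to its pullback to $X_0$. The resulting bundle $\mls L^q\otimes\spe(\mls N)^{-1}$ is trivial on $X_0$, and so it is trivial on $P_k$.

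For the kernel, note that $X$ is now smooth and proper over $W$. If $\spe(\mls N)$ is trivial, smooth and proper base change shows that the Chern class of $\mls N$ vanishes in $H^2(X_\C,\Z_\ell)$ for all $\ell\neq p$. By \ref{char0} the order of $\mls N$ is a power of $p$. \qed
\end{pg}

\section{Computations in characteristic $p$}

In this section we describe $Z_k$ along $I$.

\begin{pg}
On $S_k$ we have horizontal maps $F:\mls H^{(p)}\rightarrow\mls H$ and $V:\mls H\rightarrow\mls H^{(p)}$, induced by Frobenius and Verschiebung, with
\[
\mathrm{Ker}(F)=\mathrm{Im}(V)=\Fil^{(p)},\qquad \mathrm{Ker}(V)=\mathrm{Im}(F).
\]
Locally define
\[
\theta=F\circ e'^{(p)}\circ V\in\mls End(\mls H).
\]
This section is horizontal, because a Frobenius pullback is horizontal. By \ref{linalg} it vanishes nowhere and depends only on $e'$ modulo $\omega^\perp$.

The section $\theta$ lies in $\mls V$. Since $S_k$ is reduced, it suffices to check this at a $k$-point. There we lift $e'$ to $\tilde e\in\mls V_{\mathrm{cris}}$. The endomorphism $F\tilde e^{(p)}V=pF\tilde e^{(p)}F^{-1}$ belongs to
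\[
\mls V_{\mathrm{cris}}[1/p]\cap\End(\mls H_{\mathrm{cris}})=\mls V_{\mathrm{cris}}
\]
by \ref{facts}(d), and it reduces to $\theta$.

Put $h=[e,\theta]$. Multiplying $e$ by a unit $u$ multiplies $h$ by $u^{1-p}$. Thus $h\,e^{\otimes(p-1)}$ is a global section of $\omega^{p-1}$ on $S_k$, the Hasse invariant.
\end{pg}

The next two lemmas are the analogues for $S$ of results of Ogus on K3 surfaces \cite{Og1,Og2}.

\begin{lem}\label{hasse}
The set $\Sigma_0\subset S_k$ where $\theta\in\omega$ is finite. At a zero of $h$ outside $\Sigma_0$ we have $dh\neq0$.
\end{lem}
\begin{proof}
Along a smooth curve in $\Sigma_0$ the bundle $\omega$ would be horizontal, contradicting \ref{facts}(c). For a tangent vector $t$ we have
\begin{equation}\label{dh}
dh(t)=[\nabla_te,\theta].
\end{equation}
If $h$ and $dh$ both vanish at a point, then by \ref{facts}(c) the vector $\theta$ is orthogonal to $\omega^\perp$, and so lies in $\omega$.
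\end{proof}

\begin{lem}\label{ordinary}
For every $m$, the section $h$ does not vanish identically on any irreducible component of $Z(m)_k$.
\end{lem}
\begin{proof}
By induction on $m$ we may assume that the component is not contained in $Z(m/p^2)_k$. By \ref{primitive} and \ref{hasse} it then has a dense open subset $T$ on which $Z(m)_k$ is smooth, and on which $x_{\mathrm{dR}}\notin\omega$ and $\theta\notin\omega$.

Suppose $h=0$ on $T$. Comparing \eqref{tangent} and \eqref{dh}, we see that $x_{\mathrm{dR}}$ and $\theta$ span the same line in $\omega^\perp/\omega$ at each point of $T$.

On the other hand they are linearly independent in $\mls V$. Indeed, if $x_{\mathrm{dR}}$ were a multiple of $\theta$ at some point, then $x_{\mathrm{dR}}^{(p)}V=Vx_{\mathrm{dR}}=0$ there. So $x_{\mathrm{dR}}$ would annihilate $\Fil$, and would lie in $\omega$ by \ref{linalg}.

It follows that $x_{\mathrm{dR}}$ and $\theta$ span a horizontal subbundle of rank $2$ of $\mls V|_T$ which contains $\omega$. The Kodaira--Spencer map then has rank at most $1$ on the tangent bundle of $T$. This contradicts \ref{facts}(c), as $n>1$.
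\end{proof}

\begin{prop}\label{key}
Let $s\in S(k)$, let $R$ be the complete local ring of $S_k$ at $s$, and let $y$ be a nonzero special endomorphism at $s$. Let $(f)$ be the ideal of the locus in $\Spec(R)$ to which $y$ extends. Then the locus to which $py$ extends has ideal $(f^pg)$ for an element $g\in R$ such that
\[
(g,f^p)=(h,f^p).
\]
\end{prop}
\begin{proof}
Let $\tilde y\in\mls V(R/f^2)$ be the crystalline realization of $y$ over $R/f$. For an ideal $J$ with $(f^2)\subset J\subset(f)$, criterion \eqref{obstruction} says that $y$ extends to $R/J$ if and only if $[e,\tilde y]$ vanishes modulo $J$. Hence $[e,\tilde y]$ generates $(f)/(f^2)$. After multiplying $f$ by a unit we may write
\[
\tilde y=fe'+w,\qquad w\in\omega^\perp.
\]

Let $\varphi$ denote the $p$-th power maps $R/f\rightarrow R/f^p$ and $R/f^2\rightarrow R/f^{2p}$. They form a morphism of square-zero thickenings, compatible with the divided powers of \ref{GMcrit}. The pullback $\varphi^*y$ is an endomorphism of $A^{(p)}$ over $R/f^p$, and its realization over $R/f^{2p}$ is $\varphi^*\tilde y$. Consider the composite
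\[
x:\ A\xrightarrow{\ \mathrm{Frob}\ }A^{(p)}\xrightarrow{\ \varphi^*y\ }A^{(p)}\xrightarrow{\ \mathrm{Ver}\ }A
\]
over $R/f^p$. It reduces to $py$ modulo $f$. Thus $py$ extends to $R/f^p$, and the ideal of its locus has the form $(f^pg)$.

Frobenius and Verschiebung are defined over all of $R$. The realization of $x$ over $R/f^{2p}$ is therefore
\[
F\circ\varphi^*\tilde y\circ V=f^p\theta+F\circ\varphi^*w\circ V=f^p\theta,
\]
where the last equality holds because $w$ preserves $\Fil$. By \eqref{obstruction}, for $(f^{2p})\subset J\subset(f^p)$ the endomorphism $x$ extends to $R/J$ if and only if $f^ph\in J$. It also extends if and only if $f^pg\in J$. Hence
\[
(f^pg,f^{2p})=(f^ph,f^{2p}).
\]
Since $R$ is a domain and $f\neq0$, we may cancel $f^p$.
\end{proof}

\begin{rem}
The term $hf^p$ is the leading term of multiplication by $p$ on a formal group, as one would expect from Artin's use of the formal Brauer group \cite{Artin}. The difference between the divisors of $py$ and $y$ has been studied in mixed characteristic by Terstiege \cite{Ter} and Zhu \cite{Zhu}, who prove regularity results for it on Rapoport--Zink spaces.
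\end{rem}

Let $N\subset Z_k$ be the closure of $Z_k-I$, with its reduced structure. Let $\Sigma\subset Z_k$ be the finite set consisting of the points over $\Sigma_0$ and the singular points of $Z_k-I$.

\begin{cor}\label{structure}
The scheme $N-\Sigma$ is smooth, and $P_k-\Sigma=N-(I\cup\Sigma)$. Outside $\Sigma$, the set $N\cap I$ is the zero set of $h$ on $I$.
\end{cor}
\begin{proof}
Only the points $z\in I(k)-\Sigma$ need to be considered. In the notation of \ref{key}, the complete local rings of $I$ and $Z_k$ at $z$ are $R/f$ and $R/f^pg$. The second is nonreduced, so $z\notin P_k$.

If $h(z)\neq0$ then $g$ is a unit, and $z\notin N$.

If $h(z)=0$, then $h$ lies in the maximal ideal $\mathfrak m$ of $R$ but not in $\mathfrak m^2$, by \ref{hasse}. Since $f^p\in\mathfrak m^2$ and $(g,f^p)=(h,f^p)$, the same holds for $g$. Thus $R/g$ is regular. Furthermore $g$ does not divide $f$. Otherwise $R/(f,h)=R/g$ would have dimension $n$, contrary to \ref{ordinary} applied to $Z(m/p^2)$. So the closure of $\{f\neq0\}$ in $\Spec(R/f^pg)$ is $\Spec(R/g)$. Since $N$ is reduced and excellent, it follows that $z\in N$ and that the complete local ring of $N$ at $z$ is $R/g$.
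\end{proof}

\section{The case when $p^2$ divides $m$}\label{section5}

\begin{lem}\label{lefschetz}
Let $T$ be a projective local complete intersection of pure dimension at least $4$ over a field of characteristic $p$, and let $D\subset T$ be an ample effective Cartier divisor. Then the cokernel of $\Pic(T)\rightarrow\Pic(D_{\mathrm{red}})$ is annihilated by a power of $p$.
\end{lem}
\begin{proof}
Since $T$ is Cohen--Macaulay, $H^i(T,\mls O(-aD))=0$ for $i\leq3$ and $a\gg0$. For a sufficiently large multiple $D'$ of $D$ we therefore have
\[
H^i(D',\mls O_{D'}(-aD'))=0\qquad(i=1,2,\ a\geq1).
\]
The local rings of $T$ at closed points have depth at least $4$, and are parafactorial by \cite[XI, 3.13]{SGA2}. Under these conditions Grothendieck's Lefschetz theorem \cite[XII, 3.6]{SGA2} states that $\Pic(T)\rightarrow\Pic(D')$ is bijective. Now apply \ref{nil} to $D_{\mathrm{red}}\subset D'$.
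\end{proof}

\begin{prop}\label{extend}
For every $\mls L\in\Pic(N_\Lambda)$ there is a power $q$ of $p$ such that $\mls L^q$ extends to $X_0$.
\end{prop}
\begin{proof}
As a set, $X_0$ is the union of $N_\Lambda$ and $I_\Lambda$. The scheme $I_\Lambda$ is a projective local complete intersection of pure dimension $n-2\geq4$. By \ref{ordinary} and \ref{facts}(e), the zero scheme $D$ of $h$ on $I_\Lambda$ is an ample effective Cartier divisor. Since $\Lambda$ misses $\Sigma$, Corollary \ref{structure} shows that the scheme $N_\Lambda\cap I_\Lambda$ has reduced subscheme $D_{\mathrm{red}}$.

In the rest of the proof we replace $\mls L$ by $p$-power multiples as needed. By \ref{lefschetz} there is a line bundle $\mls L'$ on $I_\Lambda$ which agrees with $\mls L$ on $D_{\mathrm{red}}$. By \ref{nil} we may assume that $\mls L$ and $\mls L'$ are isomorphic on the scheme-theoretic intersection $N_\Lambda\cap I_\Lambda$. They then glue to a line bundle on the scheme-theoretic union $N_\Lambda\cup I_\Lambda$. This union is defined in $X_0$ by a nilpotent ideal, and another application of \ref{nil} finishes the proof.
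\end{proof}

\begin{pg}
We can now finish the proof of \ref{thm2}. Let $\mls L\in\Pic(P_k)$. By \ref{structure} the scheme $N^\circ=N-\Sigma$ is smooth and contains $P_k-\Sigma$ as a dense open subset. Extend $\mls L$ from $P_k-\Sigma$ to $N^\circ$, and pull it back to $N^\circ_\Lambda=N_\Lambda$. By \ref{extend} and \ref{compare} there are a power $q$ of $p$ and a line bundle $\mls N\in\Pic(Z_{\Qb})$ such that
\[
\mls E=\mls L^q\otimes\spe(\mls N)^{-1}\in\Pic(P_k)
\]
is trivial on $(P_k)_\Lambda$.

Choose an extension $\overline{\mls E}$ of $\mls E|_{P_k-\Sigma}$ to $N^\circ$. Let $B_1,\dots,B_t$ be the irreducible components of $N^\circ\cap I$. They are prime divisors of $N^\circ$, and by \ref{slice} the $(B_i)_\Lambda$ are the prime divisors of $N_\Lambda$ lying outside $(P_k)_\Lambda$. Hence there are integers $c_i$ such that $\overline{\mls E}(\sum c_iB_i)$ is trivial on $N_\Lambda$.

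The complement of each connected component of $N^\circ$ in its projective closure is contained in $\Sigma\cup(Z^*-Z)_k$, which has dimension at most $1$. By \ref{weil} the bundle $\overline{\mls E}(\sum c_iB_i)$ is trivial on $N^\circ$. So $\mls E$ is trivial on $P_k-\Sigma$, and therefore on $P_k$. This proves \ref{thm2}. \qed
\end{pg}

\section{Proof of \ref{thm1}}

\begin{pg}\label{K3local}
We recall the deformation theory of a K3 surface $Y$ with a primitive class $\xi$ over an algebraically closed field of characteristic $p$ (see \cite[\S1]{Del} and \cite[\S\S1--2]{Og1}). The Chern class map
\begin{equation}\label{c1inj}
c:\Pic(Y)/p\rightarrow H^2_{\mathrm{dR}}(Y)
\end{equation}
is injective. The deformation space of $Y$ is smooth of relative dimension $20$ over the Witt vectors, and the Kodaira--Spencer map identifies $H^1(Y,T_Y)$ with $\mathrm{Hom}(H^0(Y,\Omega^2),H^1(Y,\Omega^1))$. The deformation space of $(Y,\xi)$ is a flat hypersurface in it, which is smooth if and only if $c(\xi)\notin H^0(Y,\Omega^2)$.

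As in \ref{primitive}, it follows that $\mls K_{2d,k}$ is a local complete intersection of dimension $19$ with isolated singularities. It is therefore normal and locally factorial \cite[XI, 3.14]{SGA2}. In particular, removing the singular points changes neither $\Pic(\mls K_{2d,k})$ nor $\Pic(\mls M_{2d,k})$. Write $\mls M$ for the smooth locus of $\mls M_{2d}$ over $\Z_{(p)}$.
\end{pg}

\begin{pg}\label{period}
Let $L$ be the orthogonal sum of two copies of $E_8$, two hyperbolic planes, and the lattice with Gram matrix
\[
\begin{pmatrix}2d&1\\1&2p\end{pmatrix}.
\]
It has signature $(20,2)$ and is self-dual at $p$. It contains the primitive cohomology lattice of a K3 surface of degree $2d$, with the sign changed, as the orthogonal complement of a vector on which $Q$ takes the value $m=d(4dp-1)$.

We use the integral period map in the following form. There are a finite \'etale cover $\pi:U\rightarrow\mls M$ by a separated scheme, a special divisor $Z$ of degree $m$ with level structure for the lattice $L$, and an \'etale morphism
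\[
\kappa:U\rightarrow Z
\]
which is an open immersion on each connected component of $U_\C$. The last property is the Torelli theorem. For odd $p$ the morphism $\kappa$ is constructed in \cite[\S5]{MP15}, and for $p=2$ in the appendix of \cite{KM} and its erratum. A treatment for all $p$ and $d$ is in \cite[\S\S4--6]{IIK}.
\end{pg}

\begin{pg}
Let us prove (i). Since $U$ is smooth and $\kappa$ is \'etale, $\kappa$ factors through $P$. Let $O$ be the ring of integers in a finite extension of $W(\Fb)[1/p]$ over which all geometric components of $U_\Q$ are defined, and let $U'$ be a connected component of $U_O$. The morphism $U'\rightarrow P_O$ is separated and \'etale, and it is an open immersion on the generic fiber. By Zariski's main theorem it is an open immersion. Hence $\Pic(P_k)\rightarrow\Pic(U'_k)$ is surjective. Applying \ref{thm2} with $n=19$, one component $U'$ at a time, we see that $\spe:\Pic(U_{\Qb})\rightarrow\Pic(U_k)$ has torsion cokernel.

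Given $\mls L\in\Pic(\mls M_k)$, we can thus write $\pi^*\mls L^a\simeq\spe(\mls N)$ with $a>0$. The norm along the finite \'etale map $\pi$ commutes with specialization, so
\[
\mls L^{a\deg\pi}\simeq\spe(\mathrm{Nm}_\pi\,\mls N).
\]
This proves (i).
\end{pg}

\begin{pg}
Next we prove (ii) for $\mls M_{2d}$. By \cite{BLMM}, the space $\Pic(\mls M_{2d,\Qb})\otimes\Q$ is spanned by Noether--Lefschetz divisors. If $D$ is one of them, then $\spe(\mls O(D))$ is represented by the closed fiber of the closure of $D$. The geometric Picard number does not decrease under specialization, so each component of this closed fiber is a Noether--Lefschetz divisor. The assertion now follows from (i).
\end{pg}

To pass to $\mls K_{2d}$ we need the following fact, due to Ogus \cite[\S2]{Og1}. We include the argument, which applies for every $p$.

\begin{lem}\label{generic}
At a geometric generic point of $\mls K_{2d,k}$ the K3 surface has Picard number $1$.
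\end{lem}
\begin{proof}
Suppose not. The Picard scheme of a family of K3 surfaces is unramified. So there are a smooth connected scheme $T$, \'etale over $\mls K_{2d,k}$, and a class $\eta$ on the generic surface $Y$ over $k(T)$, such that $\xi$ and $\eta$ are linearly independent modulo $p$ in the geometric Picard group.

Let $\sigma$ be a nonzero $2$-form on $Y$. The classes $c(\xi)$ and $c(\eta)$ are horizontal and orthogonal to $\sigma$. Their images in $H^1(Y,\Omega^1)$ are therefore orthogonal to all $\nabla_t\sigma$, and the $\nabla_t\sigma$ span a hyperplane there. The image of $c(\xi)$ is nonzero, since $T$ is smooth. Hence
\[
c(\eta)=a\,c(\xi)+b\,\sigma,\qquad a,b\in k(T).
\]
Differentiating shows that $b\nabla_t\sigma$ lies in the span of $c(\xi)$ and $\sigma$ for all $t$. Thus $b=0$.

Now extend scalars to an algebraic closure of $k(T)$. The Chern classes lie in the subspace $H^1(Y,\Omega^1_{\mathrm{closed}})$ of $H^2_{\mathrm{dR}}(Y)$, and the Cartier operator sends each of them to its image in $H^1(Y,\Omega^1)$. This operator is $p^{-1}$-linear, so $a^{1/p}=a$ and $a\in\mathbb F_p$. This contradicts the injectivity of \eqref{c1inj}.
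\end{proof}

\begin{pg}
A surface in $\mls K_{2d,k}-\mls M_{2d,k}$ contains a $(-2)$-curve orthogonal to $\xi$, so it has Picard number at least $2$. By \ref{generic} the open substack $\mls M_{2d,k}$ is therefore dense, and every prime divisor in its complement is a Noether--Lefschetz divisor.

Let $\mls L\in\Pic(\mls K_{2d,k})$. On $\mls M_{2d,k}$, some positive power $\mls L^a$ is isomorphic to the line bundle of a combination of Noether--Lefschetz divisors. This isomorphism gives a rational section of $\mls L^a$ on the normal, locally factorial stack $\mls K_{2d,k}$. Its divisor is supported on the closures of those divisors and on the complement of $\mls M_{2d,k}$. This proves (ii) for $\mls K_{2d}$, and with it Theorem \ref{thm1}. \qed
\end{pg}

\end{document}
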